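\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,textwidth=15cm,hcentering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\overline{\mathbb E}}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{b_\triangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Rea}{Re}

\title[The vortex solid with fluctuations]{The Vortex Solid in Ginzburg--Landau Theory with Fluctuations: Symmetry Breaking and Abrikosov's Law}
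\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mixed state of Ginzburg--Landau theory can survive fluctuations as a solid. The model is a stack of continuum planes in a uniform magnetic field, with any finite number of Landau levels. Let $\eps$ be the dispersion of the coupling between planes. If $\int\eps^{-1}<\infty$, then for every field below the upper critical field and all sufficiently weak fluctuations, the continuous translation symmetry of the plane is spontaneously broken in the thermodynamic limit. This covers the three-dimensional superconductor with Ohmic damping at zero temperature, and the thermal model in dimensions five and higher. In the lowest Landau level the frozen vortex pattern has a discrete symmetry group, and for weak fluctuations it obeys Abrikosov's law with the triangular constant and an explicit shift of the critical field.

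In the opposite direction, if $\int\eps^{-1/2}=\infty$, there is no superconducting long-range order at any field. This covers the three-dimensional model at every positive temperature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that vortex matter spontaneously breaks translation symmetry in an infinite fluctuating system, and we identify a complementary class of systems in which fluctuations destroy its phase coherence. The two classes separate zero from positive temperature for the damped three-dimensional superconductor.

Abrikosov's theory \cite{Abr} is a mean-field theory: the order parameter minimizes an energy. Di Fratta and Slastikov \cite{DS} recently computed the minimum in the lowest Landau level, using the Gaussian minorants of \cite{Atomic}. It is governed by the triangular ratio $\bt\simeq1.1596$. In a real superconductor or rotating condensate, however, the order parameter is random, and its law in finite volume shares the symmetries of the energy. Whether a vortex pattern persists in infinite volume is a separate question, which minimization does not answer.

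\subsection{Landau levels and fluctuations}
Choose units in which the magnetic field is $2\pi$, and put
\[
 D=\nabla-i(0,2\pi x_1),\qquad A=D_1+iD_2=2\partial_{\bar z}+2\pi x_1 .
\]
On a magnetic torus $\int|Du|^2=\int|Au|^2+2\pi\int|u|^2$. The Ginzburg--Landau energy of one plane in a fixed field, or the Gross--Pitaevskii energy of a homogeneous rotating gas, can therefore be written as
\begin{equation}\label{eq:E}
 E(u)=\int|Au|^2-\mu|u|^2+\tfrac12|u|^4\,dx .
\end{equation}
The mixed phase, with field below $H_{c2}$, corresponds to $\mu>0$. We keep the first $n+1$ Landau levels. This ultraviolet cutoff respects the symmetries of the plane, and $n=0$ gives the lowest Landau level (LLL).

The remaining coordinates label a family $(u_j)$ of planes, which we call \emph{layers}. They are the coordinate along the field and, in a quantum model, imaginary time. The layers are coupled by a quadratic form $K$ with Fourier multiplier $\eps(k)$, and a configuration has weight
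\begin{equation}\label{eq:S}
 e^{-S},\qquad S=\frac1g\Big(\sum_jE(u_j)+K(u)\Big).
\end{equation}
The parameter $g>0$ is the temperature in a classical model and plays the role of Planck's constant in a quantum one. Josephson coupling along the field contributes a term of order $k^2$ to $\eps$. Ohmic damping by normal electrons contributes a term of order $|\omega|$, where $\omega$ is dual to imaginary time. With both terms, \eqref{eq:S} is a lattice version of the usual action for quantum fluctuations near $H_{c2}$; see \cite{Ikeda,MSig}.

\subsection{The results and their consequences}
An infinite-volume state decomposes into \emph{pure phases}, its ergodic components under shifts of the layers. Let $m(x)$ be the mean of $u_0(x)$ in a pure phase. We call the phase a \emph{vortex solid} if $|m|$ is not constant. Such a phase is not translation invariant, even up to a gauge transformation.

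Put $I=\int\eps^{-1}dk$. We prove three results.
\begin{itemize}
\item If $\mu>2(n+1)gI$, vortex solids occur in every thermodynamic limit. For $\mu<0$ they do not (Theorem~\ref{thm:solid}).
\item In the LLL, as $g\to0$, the pattern $m$ has mean density $(\mu-2gI)_+/\bt$ to leading order, and above the threshold its quartic ratio tends to $\bt$ (Theorem~\ref{thm:law}).
\item If $\int\eps^{-1/2}dk=\infty$, then $m=0$ for all $\mu$ and $g$ (Theorem~\ref{thm:none}).
\end{itemize}

The first result requires no estimate on the elasticity of the vortex lattice or on its dislocations. We regard an entire plane as one spin. The coupling between layers is reflection positive, and the resulting infrared bound costs the same amount for each flux quantum, however large the plane. It forces $m\neq0$. The magnetic flux then prevents $|m|$ from being constant.

The results have definite limits. We do not prove that $m$ is exactly periodic. Theorem~\ref{thm:none} concerns phase coherence, and does not exclude a periodic density in three dimensions at positive temperature. The cases between our two integral conditions remain open; they include the damped film and the undamped bulk at zero temperature. Throughout, the magnetic field does not fluctuate.

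\subsection{Previous results}
Without fluctuations, the triangular lattice was singled out in \cite{KRA}, the LLL problem was analysed in \cite{ABN}, and its minimum was found in \cite{DS}. For rigidity of minimizers, see \cite{Rig} in the LLL and \cite{MuSi} for point vortices.

Fluctuations of the Abrikosov lattice have been studied by physicists since \cite{Eil}. Maki and Takayama \cite{MT} found an infrared divergence in three dimensions, and Moore \cite{Moore} argued that it destroys superconducting long-range order. The nature of the ordered phase and of its melting has been debated since; see \cite{BNT} and the review \cite{RL}. A similar loss of condensation was predicted for the planar rotating Bose gas in \cite{SHM}. These arguments are perturbative or heuristic. Theorem~\ref{thm:none} proves the prediction of \cite{MT,Moore} for the model \eqref{eq:S}.

Proofs that a continuous translation symmetry is broken in a fluctuating system are scarce \cite{BL}. They include one-dimensional Coulomb systems \cite{Kunz} and the Laughlin state on a cylinder \cite{JLS}. The order theorems in \cite{HMR,GT} concern models with a reference lattice built in. We know of no earlier proof of translation symmetry breaking for vortices fluctuating in the whole plane.

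Our tools are classical. The infrared bound is due to Fr\"ohlich, Simon and Spencer \cite{FSS}, and to \cite{FILS} for long-range couplings. That an LLL order parameter cannot be uniform is already in \cite{Abr}. Theorem~\ref{thm:none} combines Mermin's inequality \cite{Mermin} with the double commutator of Girvin, MacDonald and Platzman \cite{GMP} and the weighted Poisson identity of \cite{DS}. Related theorems for lattice systems with dipole symmetry are in \cite{KS}.

\smallskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:main} defines the states and gives the precise results. Section~\ref{sec:prelim} collects the estimates common to all the proofs. Sections~\ref{sec:solid}, \ref{sec:law} and~\ref{sec:none} prove the three theorems in order.

\section{Main results}\label{sec:main}

\subsection{Notation}
Fix an integer $n\ge0$, and give
\[
 \LL^n=\{u\in C^\infty(\R^2;\C):A^{n+1}u=0\}
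\]
the topology of locally uniform convergence of all derivatives. For a large integer $N$, set $L=\sqrt N$ and $\T=(0,L)^2$. Let $\LL^n_N$ consist of the $u\in\LL^n$ with
\[
 u(x_1+L,x_2)=e^{2\pi iLx_2}u(x),\qquad u(x_1,x_2+L)=u(x).
\]
This is the sum of the first $n+1$ Landau levels of the torus, and its dimension is $(n+1)N$. It carries the inner product of $L^2(\T)$, conjugate-linear in the first argument. The integral in \eqref{eq:E} is taken over $\T$.

The magnetic translations $(\mathsf M_au)(x)=e^{2\pi ia_1x_2}u(x-a)$ commute with $D$. For $a$ in
\[
 P_N=L^{-1}\Z^2
\]
they act unitarily on $\LL^n_N$ and preserve $E$. For a function on the plane, $\Av f$ denotes the limit of its averages over expanding centred squares. This limit exists almost surely and in $L^1$ when $f$ is a stationary integrable random field.

\subsection{Couplings and equilibrium states}
The layers are indexed by $\Lambda=\prod_{a=1}^\nu\Z/\ell_a\Z$, where the $\ell_a\ge4$ are even. In direction $a$ we use a summable coupling
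\begin{equation}\label{eq:J}
 J_a(r)=\int_{[0,1)}\lambda^{|r|-1}\,d\varrho_a(\lambda),\qquad r\in\Z\setminus\{0\},
\end{equation}
with $\varrho_a$ a nonzero positive measure and $0^0=1$. Nearest-neighbour coupling is the case $\varrho_a=\delta_0$. The coupling $|r|^{-1-s}$, $s>0$, corresponds to a multiple of $\log^s(1/\lambda)\,d\lambda$. With $\hat u(k)=|\Lambda|^{-1/2}\sum_je^{-ik\cdot j}u_j$, set
\begin{equation}\label{eq:K}
\begin{aligned}
 K(u)&=\frac12\sum_{j,a,r}J_a(r)\|u_j-u_{j+re_a}\|^2=\sum_k\eps(k)\|\hat u(k)\|^2,\\
 \eps(k)&=\sum_{a,r}J_a(r)(1-\cos rk_a).
\end{aligned}
\end{equation}
The function $\eps$ is continuous and is positive for $k\ne0$.

Let $\PP_{N,\Lambda}$ be the probability measure on $(\LL^n_N)^\Lambda$ with density proportional to $e^{-S}$. In a \emph{thermodynamic limit}, $N\to\infty$, each $\ell_a$ is either fixed or tends to infinity, and at least one $\ell_a$ tends to infinity. No relation between the rates is imposed. We write $\Gamma$ for the limiting group of layers, $dk$ for Haar probability measure on its dual, and
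\[
 I=\int\frac{dk}{\eps(k)}\in(0,\infty].
\]
An \emph{equilibrium state} $\PP$ is a weak limit point, on $(\LL^n)^\Gamma$, of the measures $\PP_{N,\Lambda}$. By Lemma~\ref{lem:limit}, such states exist and are invariant under shifts of the layers and under all magnetic translations.

Let $\mathcal I$ be the $\sigma$-field of events invariant under shifts of the layers. The pure phases are the conditional laws $\PP(\,\cdot\,|\,\mathcal I)$. Their order parameter and density are
\[
 m(x)=\E[u_0(x)\,|\,\mathcal I],\qquad \rho(x)=\E[|u_0(x)|^2\,|\,\mathcal I].
\]

\subsection{Symmetry breaking and its absence}

\begin{theorem}[Vortex solid]\label{thm:solid}
Let $g>0$ and $\mu\in\R$, and let $\PP$ be an equilibrium state.
\begin{enumerate}
\item[(i)] \emph{Long-range order.} We have $\E[\overline{u_0(0)}u_j(0)]\to\E|m(0)|^2$ as $j\to\infty$. If $I<\infty$, then
\begin{equation}\label{eq:lro}
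 \E|m(0)|^2\ge\frac\mu2-(n+1)gI .
\end{equation}
\item[(ii)] \emph{Broken translations.} Almost surely on the event $m\not\equiv0$, the function $|m|$ is not constant. If $n=0$, the rigid motions preserving $|m|$ form a discrete group.
\item[(iii)] \emph{Modulation of the density.} If $n=0$ and $I<\infty$, then
\begin{equation}\label{eq:mod}
 \E\Big[\big(\Av(\rho-\Av\rho)^2\big)^{1/2}\Big]\ge\frac{(\bt-1)\mu-2\bt gI}{2\sqrt{\bt-1}} .
\end{equation}
\item[(iv)] \emph{Normal phase.} If $\mu<0$, then $\PP$ is a single pure phase, and no translation is broken.
\end{enumerate}
\end{theorem}

Thus a phase transition occurs whenever $I<\infty$. In the LLL, vortex solids have positive probability for $\mu>2gI$. For $\mu>15gI$ the right side of \eqref{eq:mod} is positive, so the broken symmetry is visible in the density itself.

To locate the transition more precisely, call a thermodynamic limit \emph{regular} if
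\[
 I_\Lambda:=\frac1{|\Lambda|}\sum_{k\neq0}\frac1{\eps(k)}\longrightarrow I<\infty .
\]

\begin{theorem}[Abrikosov's law with fluctuations]\label{thm:law}
Let $n=0$ and $I<\infty$. There is a function $\delta$, depending only on $\eps$ and $\Gamma$, with $\delta(g)\to0$ as $g\to0$, such that the following holds. Let $0<g\le1$, $\mu\ge0$ and $\bar\mu=(\mu-2gI)_+$. For every equilibrium state obtained in a regular limit,
\begin{equation}\label{eq:law}
 \E\Big[\Big(\Av|m|^2-\frac{\bar\mu}{\bt}\Big)^2\Big]
 +\E\Big[\Av|m|^4-\bt\big(\Av|m|^2\big)^2\Big]\le\delta(g)(\mu+g)^2 .
\end{equation}
Both expressions in brackets are nonnegative.
\end{theorem}

For $0\le\mu\le2gI$ this gives $\E|m(0)|^2=o(g)$. In that sense the threshold in \eqref{eq:lro} is asymptotically sharp in the LLL. If instead $\mu\ge(2+\eta)gI$ with $\eta>0$ fixed, the probability of a vortex solid tends to one as $g\to0$, and its quartic ratio tends to $\bt$ in probability.

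\begin{theorem}[Absence of superconducting order]\label{thm:none}
Suppose that $\int\eps^{-1/2}dk=\infty$. For all $n\ge0$, $g>0$ and $\mu\in\R$, every equilibrium state satisfies $m\equiv0$ almost surely. In particular, $\E[\overline{u_0(0)}u_j(0)]\to0$ as $j\to\infty$.
\end{theorem}

In the \emph{damped three-dimensional model}, $\nu=2$. The first direction is imaginary time, with $J_1(r)$ proportional to $r^{-2}$, and the second has nearest-neighbour coupling. Since $\sum_{r\ne0}r^{-2}(1-\cos r\omega)=\pi|\omega|-\omega^2/2$, we have $\eps(\omega,k)\asymp|\omega|+k^2$. The temperature is proportional to $1/\ell_1$.

\begin{corollary}\label{cor}
Fix $n\ge0$ and $\mu>0$.
\begin{enumerate}
\item[(a)] For small $g$, every equilibrium state contains vortex solids with positive probability in each of the following cases:
\begin{itemize}
\item the damped three-dimensional model at zero temperature;
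\item the thermal nearest-neighbour model in dimension $2+\nu\ge5$;
\item the thermal three-dimensional model with $J_1(r)=|r|^{-1-s}$, $0<s<1$.
\end{itemize}
\item[(b)] For every $g$, there is no superconducting long-range order in the thermal three-dimensional nearest-neighbour model, or in the damped model at any positive temperature.
\end{enumerate}
\end{corollary}

\begin{proof}
In (a), $\eps$ is comparable to $|\omega|+k^2$, $|k|^2$ and $|k|^s$, respectively, so $I<\infty$. In (b), $\int\eps^{-1/2}$ diverges logarithmically. For the damped model with $\ell_1$ fixed, the divergence comes from $\omega=0$, which has Haar measure $1/\ell_1$.
\end{proof}

Regular limits exist in all three cases of (a). For the last two, take equal sides. For the first, take $\ell_1=\ell_2^2$: the modes with $|\omega|\le t^2$ and $|k|\le t$ then contribute $O(t+\ell_2^{-1}\log\ell_2)$ to $I_\Lambda$.

\section{Analytical preliminaries}\label{sec:prelim}

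\subsection{The external input}
We use the following facts from \cite[Section~8]{DS}.

\begin{proposition}\label{prop:DS}
\begin{enumerate}
\item[(a)] There is an orthonormal basis $(\varphi_r)_{r\in\Z/N\Z}$ of $\LL^0_N$ with the following property. For $p=(a,b)/L\in P_N$, define a unitary operator in these coordinates by $(T_pc)_r=e^{-\pi i(ab+2ar)/N}c_{r+b}$. Then
\begin{equation}\label{eq:form}
 \int_\T\bar v\,v'e^{-2\pi ip\cdot x}\,dx=e^{-\pi|p|^2/2}\ip v{T_pv'},\qquad v,v'\in\LL^0_N .
\end{equation}
\item[(b)] For $v\in\LL^0_N$ and every radial Schwartz function $f$, with $\hat f(p)=\int f(x)e^{-2\pi ip\cdot x}dx$,
\[
 \sum_{p\in P_N}f(p)|\ip v{T_pv}|^2=\sum_{p\in P_N}\hat f(p)|\ip v{T_pv}|^2 .
\]
\item[(c)] There are constants $c_R\to\bt$ such that $\fint_Q|v|^4\ge c_R(\fint_Q|v|^2)^2$ for all $v\in\LL^0$ and all squares $Q$ of side $R$. Moreover, the minimum of $\fint_\T|v|^4/(\fint_\T|v|^2)^2$ over $\LL^0_N\setminus\{0\}$ tends to $\bt$ as $N\to\infty$.
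\end{enumerate}
\end{proposition}

Identity \eqref{eq:form} is the polarized form of the formula in \cite{DS}. The upper bound for the torus minimum follows from their cutoff and projection argument, applied to the triangular state. Only (c) depends on \cite{Atomic}, and we use it only for Theorem~\ref{thm:solid}(iii) and Theorem~\ref{thm:law}.

The definition of $T_p$ gives
\begin{equation}\label{eq:weyl}
 T_p^*=T_{-p},\qquad T_pT_q=e^{i\pi p\wedge q}T_{p+q},\qquad p\wedge q=p_1q_2-p_2q_1 .
\end{equation}
It also shows that $\operatorname{tr}T_p=0$ unless $p\in L\Z^2$. Computing Fourier coefficients by \eqref{eq:form}, we obtain
\begin{equation}\label{eq:berg}
 B_N(x):=\sum_r|\varphi_r(x)|^2\longrightarrow1\quad\text{uniformly as }N\to\infty .
\end{equation}
Finally, $A^{n+1}$ is elliptic and commutes with magnetic translations. Hence, with constants independent of $x$,
\begin{equation}\label{eq:ell}
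 \sup_{B_1(x)}|D^\alpha u|\le C_\alpha\|u\|_{L^2(B_2(x))},\qquad u\in\LL^n .
\end{equation}

\subsection{The thermodynamic limit}
In finite volume we write $C_\Lambda(j)=\E\fint_\T\bar u_0u_j$.

\begin{lemma}\label{lem:limit}
The finite-volume measures satisfy
\begin{equation}\label{eq:mom}
 \E\fint_\T|u_0|^4\le\mu^2+2(n+1)g .
\end{equation}
They are tight, and every limit point is invariant under shifts of the layers and all $\mathsf M_a$, $a\in\R^2$. Along a convergent subsequence,
\[
 C_\Lambda(j)\to C(j):=\E[\overline{u_0(0)}u_j(0)].
\]
Almost surely $m\in\LL^n$, and $|m|^4$, $|Dm|^4$ and $\rho^2$ are jointly stationary and integrable.
\end{lemma}

\begin{proof}
Integration by parts along $u\mapsto tu$ gives
\[
 \E\Big[\sum_j\int_\T\big(|Au_j|^2-\mu|u_j|^2+|u_j|^4\big)+K(u)\Big]=g(n+1)N|\Lambda| .
\]
Discard the nonnegative quadratic terms and use $\mu|u|^2\le\frac12\mu^2+\frac12|u|^4$. This proves \eqref{eq:mom}.

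The measure is invariant under $\mathsf M_a$ for $a\in P_N$, and $P_N$ has mesh $1/L$. So \eqref{eq:mom} and \eqref{eq:ell} bound $\E\sup_{B_1(x)}|D^\alpha u_j|^4$ uniformly in $x$, $j$ and the volume. Tightness follows. Since the mesh tends to zero, limit points are invariant under every $\mathsf M_a$.

By the same invariance, $C_\Lambda(j)$ is the expected average of $\bar u_0u_j$ over $(0,1/L)^2$. It converges to $C(j)$ by uniform integrability. The last assertion follows from the moment bounds and Jensen's inequality, because magnetic translations commute with shifts of the layers.
\end{proof}

\subsection{The infrared bound}
The next lemma is the bound of \cite{FSS,FILS} for spins in $\LL^n_N$. We include the proof to show that its constant does not depend on $N$.

\begin{lemma}\label{lem:IR}
For every unit vector $\varphi\in\LL^n_N$ and every $k\ne0$,
\[
 \E|\ip\varphi{\hat u(k)}|^2\le g/\eps(k).
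\]
\end{lemma}

\begin{proof}
For $h\in(\LL^n_N)^\Lambda$ put
\[
 Z(h)=\int e^{-K(u+h)/g}\prod_je^{-E(u_j)/g}\,du_j .
\]
\step{Step 1. Reflection.}
Cut $\Lambda$ into halves by a mirror between layers, normal to a direction $a$, and write $\ell=\ell_a$. Consider two sites on one line parallel to $e_a$, at depths $s,t\in\{1,\dots,\ell/2\}$ on opposite sides. By \eqref{eq:J}, their periodized coupling is
\[
 \int\frac{\lambda^{s-1}\lambda^{t-1}+\lambda^{\ell/2-s}\lambda^{\ell/2-t}}{1-\lambda^\ell}\,d\varrho_a(\lambda).
\]
This matrix is positive semidefinite. The cross term of $-K$ is thus a positive semidefinite bilinear form in the two halves, and its exponential is a positive definite kernel. The Cauchy--Schwarz inequality gives
\[
 Z(h)^2\le Z(h^+)Z(h^-),
\]
where $h^\pm$ agrees with $h$ on one half and is symmetric in the mirror.

\step{Step 2. Gaussian domination.}
The function $Z$ is unchanged when the same vector is added to all $h_j$, and it tends to zero at infinity modulo such additions. Hence it has a maximizer. Choose one with the fewest unequal nearest-neighbour pairs. If it had such a pair, reflection in the mirror between them would give two maximizers $h^\pm$, one of which has fewer unequal pairs. Thus the maximizer is constant, and $Z(h)\le Z(0)$.

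Expand this inequality to second order in $h$, and use invariance under $u\mapsto e^{i\theta}u$. Writing $K(h,u)$ for the Hermitian form of $K$, we find $\E|K(h,u)|^2\le gK(h)$. Now take $h_j=|\Lambda|^{-1/2}e^{ik\cdot j}\varphi$.
\end{proof}

\section{Symmetry breaking: proof of Theorem~\ref{thm:solid}}\label{sec:solid}

We bound the total density from below and the fluctuating part from above. The difference belongs to $m$, whose shape is then constrained by the magnetic field.

\begin{proof}[Proof of assertion (i)]
\step{Step 1. The fluctuating density.}
We have
\[
 C_\Lambda(j)=\frac1{|\Lambda|}\sum_ke^{ik\cdot j}\,\frac{\E\|\hat u(k)\|^2}N .
\]
Summing Lemma~\ref{lem:IR} over an orthonormal basis bounds the last fraction by $(n+1)g/\eps(k)$ for $k\ne0$. Test against continuous functions vanishing near $k=0$ and pass to the limit. The finite positive measure representing $C$ then has the form
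\[
 M_0\,\delta_0+f(k)\,dk,\qquad 0\le f\le(n+1)g/\eps .
\]
The mean ergodic theorem identifies $M_0=\E|m(0)|^2$, and the Riemann--Lebesgue lemma gives $C(j)\to M_0$. Moreover,
\begin{equation}\label{eq:depl}
 C(0)-M_0\le(n+1)gI .
\end{equation}

\step{Step 2. The total density.}
Replace every $u_j$ by $u_j+\zeta\varphi_r$, where $\zeta\in\C$. This changes neither $K$ nor $Au_j$. At $\zeta=0$, integration by parts gives
\[
 0\le\E|\partial_\zeta S|^2=\E[\partial_\zeta\partial_{\bar\zeta}S]
 =\frac{|\Lambda|}g\,\E\int_\T(2|u_0|^2-\mu)|\varphi_r|^2 .
\]
Sum over $r$ and use \eqref{eq:berg}. In the limit, $C(0)\ge\mu/2$. Together with \eqref{eq:depl}, this proves \eqref{eq:lro}.
\end{proof}

\begin{proof}[Proof of assertion (ii)]
Suppose that $|m|\equiv c>0$. Then $m=ce^{i\phi}$ with $\phi$ smooth on the plane. The field $q=\nabla\phi-(0,2\pi x_1)$ satisfies $|q|=|Dm|/c$ and $\operatorname{curl}q=-2\pi$. Stokes' theorem gives $\int_{\partial B_r}|q|\ge2\pi^2r^2$ for every $r$. Hence $\Av|Dm|=\infty$, which has probability zero by Lemma~\ref{lem:limit}.

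Now let $n=0$ and $m\not\equiv0$. Then $m=e^{-\pi x_1^2}F(z)$ with $F$ entire. Its zeros are isolated, and $\Delta\log|m|=-2\pi$ away from them. The rigid motions preserving $|m|$ form a closed group. If this group is not discrete, it contains all translations along a line or all rotations about a point.

In the first case $m$ has no zeros, and $\log|m|=-\pi t^2+c_1t+c_2$, where $t$ is the coordinate normal to the line. In the second case $m$ can vanish only at the centre, and $\log|m|=-\frac\pi2r^2+c_1\log r+c_2$, where $r$ is the distance to the centre. In both cases $\Av|m|^2=0$.

The event $\mathcal N=\{\Av|m|^2=0\}$ is translation invariant. Therefore $\E[\mathbf 1_{\mathcal N}|m(x)|^2]=\E[\mathbf 1_{\mathcal N}\Av|m|^2]=0$ for all $x$. So $m\equiv0$ almost surely on $\mathcal N$, and both cases have probability zero.
\end{proof}

\begin{proof}[Proof of assertion (iii)]
Proposition~\ref{prop:DS}(c), applied on expanding squares, gives
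\begin{equation}\label{eq:abr}
 \Av|m|^4\ge\bt(\Av|m|^2)^2\quad\text{almost surely.}
\end{equation}
Put
\[
 M=\Av|m|^2,\qquad v^2=\Av|m|^4-M^2,\qquad \sigma^2=\Av(\rho-\Av\rho)^2,
\]
with $v,\sigma\ge0$, and let $r=\rho-|m|^2$. Jensen's inequality gives $r\ge0$. By the Cauchy--Schwarz inequality,
\[
 \sigma v\ge\Av\big(\rho\,(|m|^2-M)\big)=v^2+\Av(r|m|^2)-M\Av r\ge v^2-M\Av r .
\]
Since $v\ge\sqrt{\bt-1}\,M$ by \eqref{eq:abr}, we obtain
\[
 \sigma\ge\sqrt{\bt-1}\,M-\frac{\Av r}{\sqrt{\bt-1}},
\]
which is also true when $M=0$. Take expectations. We have $\E M\ge\mu/2-gI$ by \eqref{eq:lro} and $\E\Av r\le gI$ by \eqref{eq:depl}. This gives \eqref{eq:mod}.
\end{proof}

\begin{proof}[Proof of assertion (iv)]
For $\mu<0$ the Hessian of $S$ is at least $2|\mu|/g$. The Brascamp--Lieb inequality \cite{BrLi} gives
\[
 \operatorname{Var}F\le\frac g{2|\mu|}\,\E|\nabla F|^2 .
\]
Let $F$ be a bounded smooth function, with bounded derivatives, of finitely many values $u_j(x)$. By \eqref{eq:ell}, its gradient is bounded uniformly in $N$. The average $F_R$ of $R$ distinct shifts of $F$ satisfies $|\nabla F_R|^2\le C_F/R$, because each layer enters a bounded number of its terms. Hence $\operatorname{Var}F_R\le C/R$, and this bound passes to $\PP$.

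Such functions $F$ are dense in $L^2(\PP)$, so $\PP$ is ergodic under shifts of the layers. It is translation invariant by Lemma~\ref{lem:limit}.
\end{proof}

\section{Abrikosov's law: proof of Theorem~\ref{thm:law}}\label{sec:law}

We show that, for small $g$, the fluctuations around the layer average are nearly Gaussian. Their leading effect on that average is to replace $\mu$ by $\mu-2gI$.

\begin{proof}
Put $\tau=gI$ and $s=\mu+g$. Constants $C$ depend only on $\eps$ and $\Gamma$. The symbol $o(1)$ refers to the thermodynamic limit at fixed $g$ and $\mu$. We write $\EE$ for expectation combined with the average over $x\in\T$ and $j\in\Lambda$. Decompose
\[
 u_j=w+\xi_j,\qquad w=\frac1{|\Lambda|}\sum_ju_j .
\]
Let $\gamma$ be the Gaussian measure on $\{\sum_j\xi_j=0\}$ with density proportional to $e^{-K(\xi)/g}$. Under $\gamma$, the variable $\xi_j(x)$ has variance $gI_\Lambda B_N(x)=\tau+o(1)$.

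\step{Step 1. The variational inequality.}
Let $\mathcal D$ be the expected relative entropy, with respect to $\gamma$, of the law of $\xi$ given $w$. Let $h(w)$ be the differential entropy of $w\in\C^N$. The Gibbs measure minimizes
\[
 \frac1g\,\E\sum_jE(u_j)+\mathcal D-h(w).
\]
For the Gibbs measure, $h(w)\le N\log(\pi e\,\E\|w\|^2/N)=O(N)$ by \eqref{eq:mom}.

By Proposition~\ref{prop:DS}(c) we can choose $w_0\in\LL^0_N$ with
\[
 \fint_\T|w_0|^2=\frac{\bar\mu}\bt,\qquad \fint_\T|w_0|^4=\frac{\bar\mu^2}\bt+o(1).
\]
As a competitor, take $\xi\sim\gamma$ and, independently, let $w-w_0$ be a centred complex Gaussian with variance $1/|\Lambda|$ in each coordinate. Then $\mathcal D=0$ and $h(w)=N\log(\pi e/|\Lambda|)$.

A centred complex Gaussian $\zeta$ of variance $t$ satisfies $\E|z+\zeta|^4=|z|^4+4t|z|^2+2t^2$. Comparing the two measures and multiplying by $g/(N|\Lambda|)$ therefore gives
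\begin{equation}\label{eq:var}
 \EE\Big[\tfrac12|u|^4-\mu|u|^2\Big]+\frac{g\mathcal D}{N|\Lambda|}
 \le-\frac{\bar\mu^2}{2\bt}+\tau^2-\mu\tau+o(1).
\end{equation}
Since $\frac12|u|^4-\mu|u|^2\ge\frac14|u|^4-\mu^2$, it follows that, in large volume,
\begin{equation}\label{eq:apr}
 \EE|w|^4\le\EE|u|^4\le Cs^2,\qquad \frac{g\mathcal D}{N|\Lambda|}\le Cs^2 .
\end{equation}

\step{Step 2. Coupling with a Gaussian field.}
Apply Talagrand's inequality \cite{Tal}, $W_2^2\le2\operatorname{Ent}$ for the standard Gaussian measure, conditionally on $w$. It yields a field $\xi'\sim\gamma$, independent of $w$, with
\[
 \E K(\xi-\xi')\le g\mathcal D .
\]
Put $\iota(\kappa)=\int_{\{\eps\le\kappa\}}\eps^{-1}dk$, which tends to zero with $\kappa$. Regularity implies that the measures $|\Lambda|^{-1}\sum_{k\ne0}\eps(k)^{-1}\delta_k$ converge weakly to $\eps^{-1}dk$. Use \eqref{eq:apr} on the modes with $\eps>\kappa$ and Lemma~\ref{lem:IR} on the others. This gives
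\[
 \EE|\xi-\xi'|^2\le\frac{Cs^2}\kappa+4g\,\iota(\kappa)+o(1).
\]
Lemma~\ref{lem:IR} alone gives $\EE|\xi-\xi'|^2\le4\tau+o(1)$. Use the first bound with $\kappa=g^{1/4}$ when $s<\sqrt g$, and the second otherwise. In large volume we get
\begin{equation}\label{eq:close}
 \EE|\xi-\xi'|^2\le C\eta s,\qquad \eta=\min\{1,\ g^{1/4}+\iota(g^{1/4})\}.
\end{equation}

\step{Step 3. The quartic term.}
Because $\sum_j\xi_j=0$,
\[
 \EE|u|^4=\EE|w|^4+\EE\Psi(w,\xi),\qquad
 \Psi(w,\xi)=2|w|^2|\xi|^2+\big(|\xi|^2+2\Rea\bar w\xi\big)^2\ge0 .
\]
Independence and \eqref{eq:apr} give
\[
 \EE\Psi(w,\xi')=4\tau\EE|w|^2+2\tau^2+o(1),\qquad \EE\Psi(w,\xi')^2\le Cs^4 .
\]
For $R\ge1$, consider the set where $|w|,|\xi'|\le R\sqrt s$ and $|\xi-\xi'|\le\sqrt s$. On this set
\[
 |\Psi(w,\xi)-\Psi(w,\xi')|\le CR^3s^{3/2}|\xi-\xi'| .
\]
Its complement has measure at most $C(R^{-2}+\eta)$, and there we use only $\Psi(w,\xi)\ge0$. The Cauchy--Schwarz inequality yields
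\[
 \EE\Psi(w,\xi)\ge\EE\Psi(w,\xi')-Cs^2\big(R^3\eta^{1/2}+R^{-1}\big).
\]
Choose $R=\eta^{-1/8}$ and substitute in \eqref{eq:var}. Since $\EE|u|^2\le\EE|w|^2+\tau+o(1)$ and $\mu-2\tau\le\bar\mu$, we obtain
\begin{equation}\label{eq:weff}
 \tfrac12\EE|w|^4-\bar\mu\,\EE|w|^2+\frac{\bar\mu^2}{2\bt}\le C\eta^{1/8}s^2+o(1).
\end{equation}

\step{Step 4. Passage to the order parameter.}
Let $\phi_R$ be the uniform probability measure on a box in $\Gamma$, with the boxes exhausting $\Gamma$ as $R\to\infty$. Put $u^R_j=\sum_i\phi_R(i-j)u_i$. Lemma~\ref{lem:IR} and regularity give
\[
 \limsup\EE|u^R-w|^2\le g\int\frac{|\hat\phi_R(k)|^2}{\eps(k)}\,dk ,
\]
and the right side tends to zero as $R\to\infty$. Under $\PP$, the variable $u^R_0(0)$ converges to $m(0)$ in $L^2$. Hence the law of $|w|$ under $\EE$ converges to that of $|m(0)|$.

By \eqref{eq:apr} the second moments converge, and the fourth moment is lower semicontinuous. So \eqref{eq:weff} holds with $m(0)$ in place of $w$. With $M=\Av|m|^2$, its left side then equals
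\[
 \frac12\,\E\big[\Av|m|^4-\bt M^2\big]+\frac\bt2\,\E\Big[\Big(M-\frac{\bar\mu}\bt\Big)^2\Big].
\]
The first bracket is nonnegative by \eqref{eq:abr}. This proves \eqref{eq:law} with $\delta(g)=C\eta^{1/8}$.
\end{proof}

\section{Absence of superconducting order: proof of Theorem~\ref{thm:none}}\label{sec:none}

A phase twist with planar wave vector $p$ can be accompanied by a displacement of the vortices so that it costs only $|p|^4$. We first construct these twists, and then show that their fluctuations are incompatible with $m\ne0$. In this section constants may depend on $n$, $\mu$, $g$ and $\eps$, but not on the volume.

\subsection{The cost of a twist}
We have $[A,A^*]=4\pi$. Every $u\in\LL^n_N$ has a unique expansion
\[
 u=\sum_{r=0}^n\big((4\pi)^rr!\big)^{-1/2}(A^*)^rv_r,\qquad v_r\in\LL^0_N,
\]
with $\|u\|^2=\sum\|v_r\|^2$ and $\|Au\|^2=4\pi\sum r\|v_r\|^2$. We extend $T_p$ to $\LL^n_N$ by letting it act on each $v_r$. Define the matrices
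\[
 a_q(u,u')=\big(\ip{v_r}{T_qv'_s}\big)_{r,s},\qquad a_q=a_q(u,u).
\]
The commutators of $A$ and $A^*$ with $e^{-2\pi iq\cdot x}$ are multiples of this exponential, with coefficients linear in $q$. Moving the factors $A$ to the right and $A^*$ to the left, and using \eqref{eq:form}, we find
\begin{equation}\label{eq:F}
 \int_\T|u|^2e^{-2\pi iq\cdot x}dx=F(q)\cdot a_q:=\sum_{r,s}F_{rs}(q)a_q^{rs}.
\end{equation}
Each $F_{rs}$ is a polynomial times $e^{-\pi|q|^2/2}$, and it does not depend on $N$.

\begin{lemma}\label{lem:sum}
For $u,u'\in\LL^n_N$,
\[
 \sum_{q\in P_N}e^{-\pi|q|^2/2}|a_q(u,u')|^2\le CN\int_\T\big(|u|^4+|u'|^4\big).
\]
\end{lemma}

\begin{proof}
For $v\in\LL^0_N$, Proposition~\ref{prop:DS}(b), \eqref{eq:form} and Parseval's identity give
\[
 \sum_qe^{-\pi|q|^2/2}|\ip v{T_qv}|^2=2\sum_qe^{-2\pi|q|^2}|\ip v{T_qv}|^2\le2N\int_\T|v|^4 .
\]
Polarization bounds the corresponding sum for $\ip{v_r}{T_qv_s'}$ by $CN\int(|v_r|^4+|v_s'|^4)$. Finally, $v_r$ is obtained from $u$ by applying a fixed polynomial in $A$ and $A^*$. Thus \eqref{eq:ell} gives $\|v_r\|_{L^4(\T)}\le C\|u\|_{L^4(\T)}$.
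\end{proof}

For Hermitian operators $\Theta=(\Theta_j)$, let $X_\Theta$ be the vector field generating the flow $u_j\mapsto e^{it\Theta_j}u_j$. It preserves Lebesgue measure. Extend $\Theta\mapsto X_\Theta$ complex-linearly to all operators. Then $\overline{X_\Theta}=X_{\Theta^*}$, and for every operator $O$,
\begin{equation}\label{eq:X}
 X_\Theta\ip{u_l}{Ou_j}=i\ip{u_l}{(O\Theta_j-\Theta_lO)u_j}.
\end{equation}
Given $p$ and $k$, let $X$ denote the field with $\Theta_j=e^{ik\cdot j}T_p$.

\begin{lemma}\label{lem:cost}
For $p\in P_N$ with $|p|\le1$,
\[
 \E[\bar XXS]\le CN|\Lambda|\big(|p|^4+\eps(k)\big).
\]
\end{lemma}

\begin{proof}
\step{Step 1. The quadratic terms.}
The field $X$ annihilates $\|u_j\|^2$ and $\|Au_j\|^2$. By \eqref{eq:X},
\[
 \bar XX\ip{u_l}{u_j}=-2\big(1-\cos k\cdot(l-j)\big)\ip{u_l}{u_j}.
\]
Hence \eqref{eq:K} gives $\E[\bar XXK]\le2N|\Lambda|\,C_\Lambda(0)\,\eps(k)$, and $C_\Lambda(0)$ is bounded by \eqref{eq:mom}.

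\step{Step 2. The quartic term.}
Fix a layer $j$ and put $c(q)=-2\sin(\pi q\wedge p)$. Relations \eqref{eq:weyl} and \eqref{eq:X} give
\[
 Xa_q=e^{ik\cdot j}c(q)a_{q+p},\qquad \bar Xa_q=-e^{-ik\cdot j}c(q)a_{q-p}.
\]
Define
\[
 H_q(t)=\big(F(q+t)\cdot a_q\big)\big(F(-q-t)\cdot a_{-q}\big).
\]
By \eqref{eq:F} and Parseval's identity, $Q:=\int_\T|u_j|^4=N^{-1}\sum_qH_q(0)$. Differentiate twice, using $c(q+p)=c(q)=-c(-q)$, and shift the summation index by $p$. We obtain
\begin{align*}
 \bar XXQ&=\frac2N\sum_qc(q)^2\big[H_q(-p)-H_q(0)\big]\\
 &=\frac1N\sum_qc(q)^2\big[H_q(p)+H_q(-p)-2H_q(0)\big],
\end{align*}
where the second equality uses $H_{-q}(t)=H_q(-t)$.

We have $c(q)^2\le4\pi^2|p|^2|q|^2$, and the last bracket is a second difference. Since $|a_{-q}|=|a_q|$ and $|p|\le1$, each summand is at most $C|p|^4e^{-\pi|q|^2/2}|a_q|^2$ in modulus. Lemma~\ref{lem:sum} gives $|\bar XXQ|\le C|p|^4Q$. Sum over the layers and use \eqref{eq:mom}.
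\end{proof}

\subsection{Proof of Theorem~\ref{thm:none}}

\begin{proof}
\step{Step 1. Mermin's inequality.}
For every polynomial observable $Y$, integration by parts gives
\[
 \E[XY]=\E[Y\,XS],\qquad \E|XS|^2=\E[\bar XXS].
\]
Therefore
\begin{equation}\label{eq:mermin}
 |\E[XY]|^2\le\E|Y|^2\;\E[\bar XXS].
\end{equation}
Fix $R$, let $\phi_R$ and $u^R_j$ be as in Step~4 of Section~\ref{sec:law}, and choose
\[
 Y_{p,k}=\sum_je^{-ik\cdot j}\ip{u^R_j}{T_{-p}u_j}.
\]
Formula \eqref{eq:X} gives
\[
 \E[XY_{p,k}]=iN|\Lambda|\,\Phi_{\Lambda,R}(k),\qquad
 \Phi_{\Lambda,R}(k)=\sum_l\phi_R(l)\big(1-e^{ik\cdot l}\big)C_\Lambda(-l).
\]

\step{Step 2. The sum rule.}
Use Parseval's identity in $k$, then Lemma~\ref{lem:sum} and \eqref{eq:mom}. Since $u^R_j$ is a convex combination of layers,
\[
 \sum_{|p|\le1}\sum_k\E|Y_{p,k}|^2
 =|\Lambda|\sum_j\E\sum_{|p|\le1}|\ip{u^R_j}{T_{-p}u_j}|^2\le CN^2|\Lambda|^2 .
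\]
The constant does not depend on $R$. Combining this with \eqref{eq:mermin} and Lemma~\ref{lem:cost}, we get
\begin{equation}\label{eq:rule}
 \frac1{N|\Lambda|}\sum_{0<|p|\le1}\sum_k\frac{|\Phi_{\Lambda,R}(k)|^2}{|p|^4+\eps(k)}\le C .
\end{equation}

\step{Step 3. The two limits.}
In the thermodynamic limit, $\Phi_{\Lambda,R}$ converges uniformly to the function $\Phi_R$ defined with $C$ in place of $C_\Lambda$. By Theorem~\ref{thm:solid}(i), $C(l)\to M_0=\E|m(0)|^2$ as $l\to\infty$. Hence $\Phi_R(k)\to M_0$ as $R\to\infty$, for every $k\ne0$. The points of $P_N$ have density $N$. Applying Fatou's lemma to \eqref{eq:rule}, first in the volume and then in $R$, yields
\[
 M_0^2\int dk\int_{|p|\le1}\frac{dp}{|p|^4+\eps(k)}\le C .
\]
The inner integral equals $\pi\eps^{-1/2}\arctan(\eps^{-1/2})$. It is bounded below by a positive multiple of $\eps^{-1/2}$, because $\eps$ is bounded. Since $\int\eps^{-1/2}dk=\infty$, we conclude that $M_0=0$. By stationarity and continuity, $m\equiv0$ almost surely.
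\end{proof}

\end{document}
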